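\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\D}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Rd}{{\mathbb{R}^d}}
\newcommand{\Sd}{{\mathbb{S}^{d-1}}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\us}{\underline{\sigma}}
\newcommand{\Psidel}{\Psi(-\Delta)}
\DeclareMathOperator{\dist}{dist}

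\begin{document}

\title[Liouville theorems]{Liouville theorems and critical exponents for Lane--Emden equations
with Bernstein functions of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Gidas--Spruck theorem for the equation $\Psidel u=u^p$ in $\Rd$, where $\Psi$ is a
Bernstein function. If $\lambda\Psi'(\lambda)\geq s\Psi(\lambda)$ and
$1<p<\frac{d+2s}{(d-2s)_+}$, then there is no positive solution. No boundedness, decay or symmetry
is assumed. For a class of operators containing all sums of finitely many, and at least two,
fractional Laplacians of different orders, we also decide the critical and supercritical cases. In
particular, for $p>1$ the equation $-\Delta u+(-\Delta)^su=u^p$ has a positive solution if and only
if $d>2s$ and $p>\frac{d+2s}{d-2s}$.
\end{abstract}

\maketitle

\section{\bf Introduction}

Theorems excluding positive entire solutions are basic to the theory of semilinear equations, since
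rescaling turns them into a priori bounds and estimates of singularities \cite{PQS}. The prototype
is due to Gidas and Spruck \cite{GS}: the equation $-\Delta u=u^p$ has no positive solution in $\Rd$
if $1<p<\frac{d+2}{(d-2)_+}$. For the fractional Laplacian $(-\Delta)^s$ the corresponding range is
$1<p<\frac{d+2s}{(d-2s)_+}$, see \cite{CLL}. In both cases solutions appear at the critical
exponent, and there they are explicit \cite{CGS,CLO,Li}.

Many non-local operators have different orders at small and large scales. The best known examples
are the relativistic operators and the generator $\Delta-(-\Delta)^s$ of a jump-diffusion, for which
we refer to \cite{BDVV}. Both are given by Bernstein functions $\Psi$ of the Laplacian. The problem
we address is to find the exponents $p>1$ for which
\begin{equation}\label{LE}
\Psidel u=u^p\quad\text{in }\Rd
\end{equation}
has a positive solution, the model case being
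\begin{equation}\label{mixed}
-\Delta u+(-\Delta)^su=u^p\quad\text{in }\Rd,\qquad 0<s<1.
\end{equation}

Comparison arguments are not affected by the lack of scale invariance. However, they apply equally
to super-solutions, and so they stop at the Serrin exponent $\frac{d}{d-2s}$, see \cite{FQ} for
operators of order $2s$. The Pohozaev identity reaches further, but only for solutions of finite
energy. The classical proofs in the full range use Bochner's formula or the Kelvin transform, and
\eqref{mixed} is compatible with neither. On the side of existence, Barrios, Del Pezzo and Quaas
\cite{BDQ} constructed solutions of \eqref{mixed} for $p$ slightly below $\frac{d+2}{d-2}$, so the
threshold is not that of the leading term. We do not know of an earlier determination of the
exponents for which \eqref{mixed} is solvable.

Our results compare the two quantities
$$
\sigma(\lambda)=\frac{\lambda\Psi'(\lambda)}{\Psi(\lambda)}\qquad\text{and}\qquad
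s_p=\frac{d(p-1)}{2(p+1)}.
$$
The second one is determined by $p=\frac{d+2s_p}{d-2s_p}$. Assuming $\inf\sigma>0$, we show in every
dimension that \eqref{LE} has
$$
\text{no positive solution if }\ s_p<\inf_{\lambda>0}\sigma(\lambda),\qquad
\text{positive solutions if }\ s_p>\limsup_{\lambda\downarrow0}\sigma(\lambda).
$$
For \eqref{mixed} both bounds equal $s$. We prove that there is no positive solution of
\eqref{mixed} for $s_p=s$ either, in contrast with the pure fractional equation.

The main tool is an inequality for the interaction of two intervals. It is the one behind continuous
Steiner symmetrization \cite{Br,CHVY}. As far as we are aware, its use in a localized virial
estimate comes from the recent work \cite{OAI} on the Lane--Emden conjecture, where the kernel is
Newtonian, and we claim no originality for this device. In our setting the Pohozaev kernel can change
sign and is only positive definite, so the localization has to preserve positive definiteness. At
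the critical exponent the resulting estimate is no longer coercive, and most of our work goes into
this case. There we also use a Harnack inequality of Schoen's type (see \cite{LZ}), which we prove by
a blow-up analysis in the manner of \cite{JLX}.

Section 2 collects the estimates of the Green function that follow from subordination. In Section 3
we first convert \eqref{LE} into an integral equation by a probabilistic argument. We then derive a
localized Pohozaev inequality (Proposition \ref{Ploc}) and the subcritical Liouville theorem
(Theorem \ref{Tsub}). The critical exponent is treated in Theorem \ref{Tcrit}. We close with the
existence result (Theorem \ref{Tex}) and the complete answer for \eqref{mixed} (Corollary \ref{Cor}).

\section{\bf Subordinate Brownian motion and its Green function}

We consider non-zero Bernstein functions vanishing at the origin, that is,
$$
\Psi(\lambda)=b\lambda+\int_{(0,\infty)}(1-e^{-\lambda t})\,\nu(\D t),\qquad b\geq0,\quad
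\int(t\wedge1)\,\nu(\D t)<\infty;
$$
a general reference is \cite{SSV}. By concavity $0<\sigma\leq1$. We write
$$
\us=\inf_{\lambda>0}\sigma(\lambda),\qquad \sigma_0=\limsup_{\lambda\downarrow0}\sigma(\lambda).
$$
The following condition is in force in the whole paper.

\begin{assumption}\label{A1}
We have $\us>0$. Thus $\Psi(\theta\lambda)\geq\theta^{\us}\Psi(\lambda)$ for all $\theta\geq1$ and
$\lambda>0$.
\end{assumption}

\begin{example}\label{Ex}
The indices of some standard functions are as follows.
\begin{itemize}
\item[(i)] $\Psi(\lambda)=\sum_{i=1}^na_i\lambda^{s_i}$ with $a_i>0$, $0<s_1<\dots<s_n\leq1$: here
$\us=\sigma_0=s_1$.
\item[(ii)] $\Psi(\lambda)=\int\lambda^\beta\,\varrho(\D\beta)$, where $\varrho\neq0$ is a finite
measure with compact support in $(0,1]$: here $\us=\sigma_0=\min\operatorname{supp}\varrho$.
\item[(iii)] $\Psi(\lambda)=(\lambda+m^2)^s-m^{2s}$ with $m>0$, $0<s<1$: here $\us=s$, $\sigma_0=1$.
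\item[(iv)] $\Psi(\lambda)=\lambda^s\log^\beta(1+\lambda)$ with $s>0$, $0<\beta\leq1-s$: here
$\us=s$, $\sigma_0=s+\beta$.
\end{itemize}
\end{example}

Let $q_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$. Let $(X_t)_{t\geq0}$ be the Brownian motion with this
transition density, time-changed by an independent subordinator with Laplace exponent $\Psi$. Since
$\Psi$ is unbounded, the transition operators $P_t$, $t>0$, of this process have densities. Its
generator is
\begin{equation}\label{gen}
-\Psidel u(x)=b\Delta u(x)+\frac12\int_\Rd\big(u(x+z)+u(x-z)-2u(x)\big)J(z)\,\D z,
\qquad J=\int q_t\,\nu(\D t).
\end{equation}
Let $U$ be the potential measure of the subordinator, whose Laplace transform is $1/\Psi$. Then
$\int_0^\infty P_tg\,\D t=G*g$ for $g\geq0$, where
$$
G(x)=\int_{(0,\infty)}q_t(x)\,U(\D t)
$$
is the Green function. It is radially non-increasing, and we also write $G(r)$ for its value at
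$|x|=r$. Kernels are identified with the operators they define, so that $Gg=G*g$. Pointed brackets
denote the pairing in $L^2$, $B_R(x)$ is an open ball, $B_R=B_R(0)$, and $p'=\frac p{p-1}$.

\begin{lemma}\label{Lgreen}
We have
\begin{equation}\label{Gtwo}
G(r)\asymp\int_r^\infty\frac{\D\rho}{\rho^{d+1}\Psi(\rho^{-2})},\qquad r>0.
\end{equation}
If this is finite, then $G$ is smooth away from the origin and $|\nabla^jG(x)|\leq C_j|x|^{-j}G(x)$.
The constants depend only on $d$, $j$ and $\us$.
\end{lemma}

\begin{proof}
By \cite[Prop.~III.1]{Be}, $U([0,t])\asymp1/\Psi(1/t)$ with absolute constants. Hence
$$
I(r)=\int(r^{-d}\wedge t^{-d/2})\,U(\D t)=d\int_r^\infty U([0,\rho^2])\rho^{-d-1}\,\D\rho
$$
is comparable to the integral in \eqref{Gtwo}. From
$|x|^j|\nabla^jq_t(x)|\leq C_j(|x|^{-d}\wedge t^{-d/2})$ we get $|x|^j|\nabla^jG(x)|\leq C_jI(|x|)$
for $j\geq0$. By Assumption \ref{A1} there is $A>1$ such that $U([0,t])\leq U((t,At])$ for all $t$.
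Therefore $I(r)\leq(1+A^{d/2})\int_{(r^2,\infty)}t^{-d/2}U(\D t)\leq CG(r)$.
\end{proof}

Thus either $G\equiv\infty$, or $1/\Psi(|\xi|^2)$ is locally integrable and the process is transient.
Consider the second case. Then \eqref{Gtwo} gives
\begin{equation}\label{Gdoub}
G(r)\geq\frac{c}{r^d\Psi(r^{-2})},\qquad G(\theta r)\leq C\theta^{-d}G(r),\qquad r>0,\ 0<\theta\leq1,
\end{equation}
and also $G(r)\leq Cr^{\kappa-d}$ for $r\leq1$, with $\kappa=\us/2$. We define the Pohozaev kernel
and its quadratic form by
$$
K(x)=\frac{2d}{p+1}G(x)+x\cdot\nabla G(x),\qquad \cQ(g)=\langle g,Kg\rangle .
$$
Let $g$ be bounded with compact support, and let $\widehat g$ be its unitary Fourier transform.
Integrating Plancherel's formula for $q_t$ against $U$, we find
$$
\iint G(\theta(x-y))g(x)g(y)\,\D x\,\D y=\theta^{-d}\int\frac{|\widehat g(\xi)|^2}{\Psi(\theta^{-2}|\xi|^2)}\,\D\xi .
$$
The value and the derivative at $\theta=1$ give
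\begin{equation}\label{Four}
\langle g,Gg\rangle=\int\frac{|\widehat g(\xi)|^2}{\Psi(|\xi|^2)}\,\D\xi,\qquad
\cQ(g)=2\int\big(\sigma(|\xi|^2)-s_p\big)\frac{|\widehat g(\xi)|^2}{\Psi(|\xi|^2)}\,\D\xi .
\end{equation}

\section{\bf Liouville theorems}

\subsection{Solutions and their integral representation}

For a non-negative $u\in C^2(\Rd)$ the integral in \eqref{gen} is well defined in
$(-\infty,\infty]$. Hence the following definition needs no growth condition.

\begin{definition}
A solution of \eqref{LE} is a non-negative function $u\in C^2(\Rd)$ which satisfies the equation at
every point, with $\Psidel$ given by \eqref{gen}. We write $f=u^p$.
\end{definition}

\begin{lemma}\label{Lrep}
If $u\not\equiv0$ is a solution, then the process is transient and $u=Gf$ everywhere. In particular,
$u>0$. Conversely, a bounded positive Borel function with $u=Gu^p$ is a smooth solution.
\end{lemma}

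\begin{proof}
Let $\mathfrak t_r$ be the first exit time from $B_r(x)$. Apply Dynkin's formula to $\chi_nu$, where
$\chi_n\uparrow1$ are smooth cut-offs with $\chi_n=1$ on $B_n$. For large $n$ the functions
$\Psidel(\chi_nu)$ are bounded and decrease to $f$ on $B_r(x)$. Thus
\begin{equation}\label{Dyn}
u(x)=\ex^x[u(X_{\mathfrak t_r})]+\ex^x\Big[\int_0^{\mathfrak t_r}f(X_t)\,\D t\Big].
\end{equation}
Letting $r\to\infty$ we get $Gf\leq u$, which forces transience. Put $h=u-Gf\geq0$. Let $\omega$ be
the exit distribution from $B_1$ and $\gamma$ the expected occupation measure up to the exit time,
both for the process started at $0$. These measures are symmetric, and $0<\gamma(\Rd)<\infty$. By
\eqref{Dyn} and the strong Markov property,
$$
u=u*\omega+f*\gamma,\qquad Gf=Gf*\omega+f*\gamma .
$$
Hence $h=h*\omega$ and $\sum_nf*\gamma*\omega^{*n}\leq Gf<\infty$. Since $h^p\leq f$, Jensen's
inequality gives
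$$
(h*\gamma)^p=(h*\gamma*\omega^{*n})^p\leq\gamma(\Rd)^{p-1}f*\gamma*\omega^{*n}\longrightarrow0 .
$$
So $h=0$ almost everywhere, and $P_tu=P_tGf\leq Gf$ for $t>0$. By Fatou's lemma
$u\leq\liminf_{t\to0}P_tu\leq Gf$ at every point.

For the converse, write $u=G(\chi f)+G((1-\chi)f)$ with a smooth cut-off $\chi$. By Lemma
\ref{Lgreen} the second term is smooth in the interior of $\{\chi=1\}$. Moreover,
$\|G(\cdot+z)-G\|_{L^1(B_R)}\leq C_R|z|^\kappa$ for $|z|\leq1$, so the first term is locally better
than $\chi f$ by $\kappa$ in the H\"older--Zygmund scale. As $u>0$, iteration shows that $u$ is
smooth. Now divide $u-P_tu=\int_0^tP_rf\,\D r$ by $t$ and let $t\to0$.
\end{proof}

In view of this lemma, we assume transience from now on.

\begin{lemma}\label{Lmass}
Let $f\geq0$ on $\Rd$ and $B=B_R(x_0)$. Suppose that $u$ is a bounded positive function on $B$ with
$u\geq Gf$ and $f=u^p$ there. Put $\fm=\int_Bf$ and $a=(\fm/|B|)^{1/p}$. Then
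$$
\int_\Rd G(R+|y-x_0|)f(y)\,\D y\leq\inf_Bu\leq a\leq C\,\Psi(R^{-2})^{1/(p-1)} .
$$
\end{lemma}

\begin{proof}
The first two inequalities are clear. By \eqref{Gdoub} the integral is at least
$G(2R)\fm\geq ca^p/\Psi(R^{-2})$, and the third follows.
\end{proof}

\subsection{A localized Pohozaev inequality and the subcritical range}

We need the interval inequality on $\RR\times Y$, where $Y$ is either $\RR^{d-1}$ or $\Sd$. Let
$k(t;y,y')\geq0$ be a Borel function which is symmetric in $(y,y')$, even in $t$, and $C^1$ and
non-increasing for $t>0$. We regard $k$ and $t\partial_tk$ as kernels on $\RR\times Y$, acting by
convolution in $t$, and assume that both are locally integrable on $(\RR\times Y)^2$.

\begin{lemma}\label{Lint}
Let $g\geq0$ be bounded and lower semicontinuous with compact support. For $x=(t,y)$ and
$0<\ell<g(x)$, let $x_\ell^\pm$ be the end points of the maximal interval in $\RR\times\{y\}$ which
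contains $x$ and on which $g>\ell$. Then
$$
\big\langle g,(k+\tfrac12t\partial_tk)g\big\rangle\leq
\int\!\!\int_0^{g(x)}\frac{kg(x_\ell^-)+kg(x_\ell^+)}2\,\D\ell\,\D x .
$$
Equality holds if $g$ is even in $t$ and non-increasing in $|t|$.
\end{lemma}

\begin{proof}
Replacing $k$ by $k\wedge n$ and letting $n\to\infty$ at the end, we may suppose that $k$ is locally
absolutely continuous in $t$. Fix $y,y'$ and intervals $I=(\alpha,\beta)$, $I'=(\alpha',\beta')$ with
centres $m,m'$, and put $k_I(t)=\int_Ik(t-t')\,\D t'$. For $k=k(t-t')$ we have
$$
2k+(t-t')k'=\partial_t\big((t-m)k\big)+\partial_{t'}\big((t'-m')k\big)+(m-m')k' .
$$
The integral of this expression over $I\times I'$ is
$$
|I|\,\frac{k_{I'}(\alpha)+k_{I'}(\beta)}2+|I'|\,\frac{k_I(\alpha')+k_I(\beta')}2
+(m-m')\big(k_{I'}(\beta)-k_{I'}(\alpha)\big).
$$
Since $k_{I'}(t)$ is a non-increasing function of $|t-m'|$, the last term is non-positive. It
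vanishes if $m=m'$. Drop it, sum over the components $I$ of $\{g(\cdot,y)>\ell\}$ and $I'$ of
$\{g(\cdot,y')>\ell'\}$, integrate in $\ell,\ell',y,y'$, and divide by $2$.
\end{proof}

We apply this to $G$ on the lines parallel to $e\in\Sd$, and average with respect to the uniform
probability measure $\D e$. The average of $(x\cdot e)(e\cdot\nabla G)$ is $\frac1dx\cdot\nabla G$,
and $G+\frac1{2d}x\cdot\nabla G=\frac p{p+1}G+\frac1{2d}K$. With
$\rho_\ell(x,e)=\inf\{\rho>0:g(x+\rho e)\leq\ell\}$ we obtain
\begin{equation}\label{Stein}
\frac p{p+1}\langle g,Gg\rangle+\frac1{2d}\cQ(g)\leq
\int_\Rd\int_0^{g(x)}\!\!\int_{\Sd}Gg\big(x+\rho_\ell(x,e)e\big)\,\D e\,\D\ell\,\D x ,
\end{equation}
with equality if $g$ is radially non-increasing.

\begin{proposition}[\textbf{Localized Pohozaev inequality}]\label{Ploc}
Let $u$ be a positive solution, and let $B=B_R(x_0)$, $\fm$ and $a$ be as in Lemma \ref{Lmass}. Put
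$$
\delta(x)=\Big(1-\frac{|x-x_0|}R\Big)_+,\qquad\phi=\delta^{dp'},\qquad g=\phi f,\qquad
E=\int\phi^2u^{p+1}.
$$
For every $\varepsilon>0$ there is $C_\varepsilon$, independent of $u$ and $B$, such that
\begin{equation}\label{loc}
|\langle g,Gg\rangle-E|\leq\varepsilon E+C_\varepsilon a\fm,\qquad
\cQ(g)\leq\varepsilon E+C_\varepsilon a\fm .
\end{equation}
Moreover, $a\fm\leq C\big(R^{2s_p}\Psi(R^{-2})\big)^{d/(2s_p)}$.
\end{proposition}

\begin{proof}
The last claim follows from Lemma \ref{Lmass}, since $a\fm=|B|a^{p+1}$ and
$\frac{p+1}{p-1}=\frac d{2s_p}$. Let $\varepsilon<1$. For $n=d$ and $n=dp'$ we have the elementary
bound
\begin{equation}\label{elem}
|\delta(y)^n-\delta(x)^n|\leq\varepsilon\delta(x)^n+C_\varepsilon\Big(1\wedge\frac{|x-y|}R\Big)^d .
\end{equation}
If $x\in B$, then \eqref{Gdoub} gives $(1\wedge|x-y|/R)^dG(x-y)\leq CG(R+|y-x_0|)$. Hence, by
$u=Gf$ and Lemma \ref{Lmass},
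\begin{equation}\label{point}
|Gg-\phi u|\leq\varepsilon\phi u+C_\varepsilon a\quad\text{in }B .
\end{equation}
Integration against $g$ proves the first part of \eqref{loc}.

Next consider a point $z=x+\rho e$, $\rho=\rho_\ell(x,e)$, in \eqref{Stein}. By continuity
$g(z)=\ell$, so $z\in B$ and $\phi(z)u(z)=\ell^{1/p}\delta(z)^d$. From \eqref{elem} and \eqref{point},
$$
Gg(z)\leq(1+\varepsilon)^2\ell^{1/p}\delta(x)^d+C_\varepsilon\ell^{1/p}(\rho/R)^d+C_\varepsilon a .
$$
The segments from $x$ to $z$ lie in $\{g>\ell\}$, and $|\{g>\ell\}|\leq|B|\wedge(\fm/\ell)$. Polar
coordinates centred at $x$ therefore give
$$
\ell^{1/p}\int_\Sd(\rho/R)^d\,\D e\leq\ell^{1/p}\frac{|\{g>\ell\}|}{|B|}\leq a .
$$
Finally, $\delta^dg^{1+1/p}=\phi^2u^{p+1}$. So the right hand side of \eqref{Stein} is at most
$(1+\varepsilon)^2\frac p{p+1}E+C_\varepsilon a\fm$. Together with the first part of \eqref{loc} this
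gives $\cQ(g)\leq8d\varepsilon E+C_\varepsilon a\fm$, and it remains to rename $\varepsilon$.
\end{proof}

\begin{theorem}[\textbf{Subcritical Liouville theorem}]\label{Tsub}
Let $d\geq1$ and $s_p<\us$, that is, $1<p<\frac{d+2\us}{(d-2\us)_+}$. Then $u\equiv0$ is the only
solution of \eqref{LE}.
\end{theorem}

\begin{proof}
Suppose that $u$ is a positive solution, and take $x_0=0$ and $R\geq1$. By \eqref{Four} we have
$\cQ(g)\geq2(\us-s_p)\langle g,Gg\rangle$. Since $E$ is finite, \eqref{loc} with a small
$\varepsilon$ yields $E\leq Ca\fm$. Also,
$R^{2s_p}\Psi(R^{-2})\leq\Psi(1)R^{2(s_p-\us)}$. Thus $\int_{B_{R/2}}u^{p+1}\to0$ as $R\to\infty$,
a contradiction.
\end{proof}

\begin{remark}
The positivity of $\cQ$ cannot be read off from the sign of $K$. For \eqref{mixed} with
$s_p=s<\frac12$, the symbol of $K$ is $2(1-s)|\xi|^2(|\xi|^2+|\xi|^{2s})^{-2}$, which tends to zero
at the origin. Hence $K$ takes negative values, and this remains so for slightly smaller $p$.
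\end{remark}

\subsection{The critical exponent}

For $\Psi(\lambda)=\lambda^s$ there are positive solutions when $s_p=s$. We show that a term of
higher order removes them.

\begin{assumption}\label{A2}
We have $\Psi(\lambda)=\lambda^s+\Phi(\lambda)$, where $0<s<1$ and $\Phi\not\equiv0$ is a Bernstein
function with $\inf_{\lambda>0}\lambda\Phi'(\lambda)/\Phi(\lambda)>s$.
\end{assumption}

In this case $\us=\sigma_0=s$.

\begin{theorem}[\textbf{Critical Liouville theorem}]\label{Tcrit}
Let Assumption \ref{A2} hold, $d>2s$ and $p=\frac{d+2s}{d-2s}$. Then $u\equiv0$ is the only solution
of \eqref{LE}.
\end{theorem}

Throughout this subsection we keep these hypotheses and suppose that $u$ is a positive solution. Put
$\tau=\frac{d-2s}2=\frac d{p+1}$. We start with some preparations.

\smallskip\noindent\emph{Kernel bounds.} By \eqref{Gtwo}, $G(r)\leq Cr^{-2\tau}$ for all $r$, and
$G(r)\geq cr^{-2\tau}$ for $r\geq1$. For $r\leq1$ we also have $G(r)\leq Cr^{\kappa'-d}$ with some
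$\kappa'>2s$, so $G\in L^{d/2\tau}_{\rm loc}$. Let
$\Theta(x,R)=\int(R+|y-x|)^{-2\tau}f(y)\,\D y$. For $B=B_R(x)$ with $R\geq1$, Lemma \ref{Lmass} gives
\begin{equation}\label{mass}
R^{-2\tau}\int_Bf\leq C\Theta(x,R)\leq C\inf_Bu\leq\frac C{|B|}\int_Bu\leq CR^{-\tau}.
\end{equation}
We have $\lambda\Psi'-s\Psi\geq c\Phi\geq c(\lambda\wedge1)$, and $Gg$ has Fourier transform
$\widehat g/\Psi(|\cdot|^2)$. So \eqref{Four} shows that for every $L>0$
\begin{equation}\label{coer}
\cQ(g)\geq c_L\iint_{|x-y|<L}\big(Gg(x)-Gg(y)\big)^2\,\D x\,\D y\geq0 .
\end{equation}

\smallskip\noindent\emph{Rescaling.} The function $r^\tau u(x_0+r\,\cdot)$ solves the integral
equation with the kernel $G_r=r^{2\tau}G(r\,\cdot)$. This is the Green function for
$r^{2s}\Psi(r^{-2}\lambda)$, and the form $\cQ$ is invariant under the rescaling. The bounds
$G_r\leq C|x|^{-2\tau}$ and $|\nabla^jG_r|\leq C_j|x|^{-j}G_r$ are uniform in $r$. The lower bound on
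the kernel and \eqref{mass} hold at radii at least $1/r$. As $r\to\infty$, the symbols decrease to
$\lambda^s$. Hence $G_r\to G_\infty=c_{d,s}|x|^{-2\tau}$ as distributions, and by the derivative
bounds also in $C^1_{\rm loc}(\Rd\setminus\{0\})$.

Splitting the integral equation at $\partial B_\rho(x)$ and using these kernel bounds, we see that
the modulus of continuity of a rescaled solution at $x$ is controlled by $\rho$ and its supremum on
$B_\rho(x)$, uniformly in $r$. We deduce the following property.
\begin{itemize}
\item[(C)] Let $u_n=r_n^\tau u(x_n+r_n\,\cdot)$ with $r_n\to\infty$ be locally uniformly bounded in
$\Omega=\Rd$ or $\Omega=\Rd\setminus\{0\}$. Then a subsequence converges locally uniformly in
$\Omega$ to a function $w$ with $w=G_\infty w^p$ in $\Omega$.
\end{itemize}
Here the passage to the limit in the equation is justified by \eqref{mass}, which for fixed
$\epsilon,M$ and large $n$ gives
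\begin{equation}\label{tails}
\int_{B_\epsilon}u_n^p\leq C\epsilon^\tau,\qquad\int_{|y|>M}|y|^{-2\tau}u_n^p\,\D y\leq CM^{-\tau}.
\end{equation}

\smallskip\noindent\emph{An exact identity.} For a compactly supported Lipschitz vector field $V$,
$$
-\frac1{p+1}\int u^{p+1}\operatorname{div}V=-\int\operatorname{div}(fV)\,Gf
=\frac12\iint\big(V(x)-V(y)\big)\cdot\nabla G(x-y)f(x)f(y).
$$
For the second equality, replace $G$ by the smooth kernel $\int_{(\epsilon,\infty)}q_t\,U(\D t)$,
integrate by parts, symmetrize, and let $\epsilon\to0$ by dominated convergence. Take $V=\chi^2x$
with $\chi$ Lipschitz and compactly supported, and use $u^{p+1}=fGf$. This gives
\begin{equation}\label{exact}
\cQ(\chi f)=-\frac2{p+1}\int u^{p+1}x\cdot\nabla(\chi^2)-\frac12\iint W(x,y)f(x)f(y),
\end{equation}
where
$$
W(x,y)=\big(\chi(x)-\chi(y)\big)^2K(x-y)+\big(\chi(x)^2-\chi(y)^2\big)(x+y)\cdot\nabla G(x-y).
$$
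In particular, let $\Sigma=\{\rho\leq|x|\leq(1+\theta)\rho\}$ with $0<\theta\leq1$, and let $\chi$ be
the continuous function which equals $1$ in $B_\rho$, vanishes outside $B_{(1+\theta)\rho}$, and is
affine in $|x|$ on $\Sigma$. Then $|W|\leq C\theta^{-1}G(x-y)$. Separating the pairs with a point in
$\Sigma$, we get
\begin{equation}\label{shell}
\Big|\cQ(\chi f)+2\int_{|x|<\rho}\int_{|y|>(1+\theta)\rho}
\big(\tau G(x-y)+x\cdot\nabla G(x-y)\big)f(x)f(y)\Big|\leq\frac C\theta\int_\Sigma u^{p+1}.
\end{equation}
Both formulae hold for rescaled solutions too, with the same constant.

\begin{lemma}\label{Lreg}
There are $\eta,C>0$ such that, for $u$ and all its rescalings and every ball $B=B_R(x_0)$,
$$
\sup_Bu\int_Bf\leq\eta\quad\text{implies}\quad u(x_0)\leq C\Theta(x_0,R).
$$
Moreover, $u$ is bounded and uniformly continuous.
\end{lemma}

\begin{proof}
Let $x$ maximize $(R-|x-x_0|)^{2\tau}u(x)$ in $B$, and put $\rho=\frac12(R-|x-x_0|)$. Then
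$u\leq4^\tau u(x)$ on $B'=B_\rho(x)$, and
$$
u(x)\leq\int_{B'}G(x-y)f(y)\,\D y+C(R/\rho)^{2\tau}\Theta(x_0,R).
$$
If the integral is at most $u(x)/2$, then $u(x_0)\leq(2\rho/R)^{2\tau}u(x)\leq C\Theta(x_0,R)$. Since
$G\leq C|x|^{2s-d}$, the integral is bounded by
$$
C\Big(\int_Bf\Big)^{2s/d}\Big(\sup_{B'}f\Big)^{1-2s/d}
=C\Big(\sup_{B'}u\int_Bf\Big)^{2s/d}\sup_{B'}u\leq C\eta^{2s/d}u(x).
$$
This proves the first claim.

Since $\sigma-s\geq c$ on $[1,\infty)$, we have $\cQ(g)\geq c\langle g,Gg\rangle-C\|g\|_1^2$ by
\eqref{Four}. Proposition \ref{Ploc} with $R=1$ now gives $\int_{B_{1/2}(x_0)}u^{p+1}\leq C$ for all
$x_0$. Repeat the argument above with $R\leq\frac12$. By H\"older's inequality and
$(p-1)\frac d{2s}=p+1$, the integral over $B'$ is at most $C\|G\|_{L^{d/2\tau}(B_R)}u(x)$. This is at
most $u(x)/2$ for a small fixed $R$. Hence $u(x_0)\leq CR^{-2\tau}\Theta(x_0,1)\leq C$. Uniform
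continuity follows from the remark preceding (C).
\end{proof}

The next lemma uses the classification in \cite{CLO,Li}: every positive, locally bounded solution of
$w=G_\infty w^p$ in $\Rd$ has the form $c_1(c_2+|x-x_1|^2)^{-\tau}$ with $c_1,c_2>0$.

\begin{lemma}\label{Lhar}
There are $\varepsilon_0,C>0$ such that, if $R\geq1$ and $u\leq\varepsilon_0$ on $B_{2R}(x_0)$, then
$$
\sup_{B_R(x_0)}u\,\inf_{B_{2R}(x_0)}u\leq CR^{-2\tau}\qquad\text{and}\qquad
\int_{B_R(x_0)}u^{p+1}\leq C .
$$
\end{lemma}

\begin{proof}
The second bound follows from the first and \eqref{mass}. If the first fails, there are balls
$B_{2R_n}(y_n)$ with $R_n\geq1$ on which $u\leq1/n$, such that $R_n^{2\tau}S_nI_n\to\infty$. Here
$S_n$ and $I_n$ denote the supremum and the infimum in question. By \eqref{mass},
$R_n^\tau S_n\to\infty$. Let $x_n$ maximize $(2R_n-|x-y_n|)^{2\tau}u(x)$ in $B_{2R_n}(y_n)$, and put
$$
d_n=\tfrac12(2R_n-|x_n-y_n|),\quad r_n=u(x_n)^{-1/\tau},\quad L_n=d_n/r_n,\quad
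u_n=r_n^\tau u(x_n+r_n\,\cdot),\quad f_n=u_n^p .
$$
We have $r_n\to\infty$, $d_n\leq R_n$ and $(2d_n)^{2\tau}r_n^{-\tau}\geq R_n^{2\tau}S_n$. It follows
that
\begin{equation}\label{blow}
L_n\to\infty,\qquad u_n(0)=1,\qquad u_n\leq4^\tau\ \text{in }B_{L_n},\qquad
L_n^{2\tau}\inf_{B_{L_n}}u_n\to\infty .
\end{equation}
By (C) we may assume that $u_n\to w$, where $w$ has the form stated above. Put $M=\int w^p$, and let
$A$ be any number with $w\leq\frac A2(1+|x|)^{-2\tau}$. Let $\rho_n$ be the largest radius such that
$u_n\leq A(1+|x|)^{-2\tau}$ in $B_{\rho_n}$. Then $\rho_n\to\infty$, and $\rho_n=o(L_n)$ by
\eqref{blow}. There is a point $z_n$ with $|z_n|=\rho_n$ and $u_n(z_n)=A(1+\rho_n)^{-2\tau}$.

Apply \eqref{shell} to $u_n$ with $\rho=\rho_n/4$ and $\theta=1$. The right hand side is
$O(\rho_n^{-d})$. In the double integral we have
$$
\big|\tau G_{r_n}(x-y)+x\cdot\nabla G_{r_n}(x-y)-\tau G_{r_n}(y)\big|\leq C\frac{|x|}{\rho_n}G_{r_n}(y).
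$$
By dominated convergence the integrals of $f_n$ over $B_{\rho_n/4}$ and $B_{\rho_n/2}$ tend to $M$,
and $\rho_n^{-1}\int_{B_{\rho_n/4}}|x|f_n\to0$. Since $\cQ\geq0$, we conclude that
$$
\int_{|y|>\rho_n/2}|y|^{-2\tau}f_n(y)\,\D y=O(\rho_n^{-d})=o(\rho_n^{-2\tau}).
$$
In particular, the integral of $f_n$ over $B_{\rho_n/4}(z_n)$ tends to zero. For large $n$ this ball
lies in $B_{L_n}$, where $u_n\leq4^\tau$. Hence Lemma \ref{Lreg} applies, and
$$
A(1+\rho_n)^{-2\tau}=u_n(z_n)\leq C\int(\rho_n+|y|)^{-2\tau}f_n(y)\,\D y\leq C(M+o(1))\rho_n^{-2\tau}
$$
with $C$ independent of $A$. This is impossible if $A>CM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tcrit}]
Decrease $\varepsilon_0$ so that $Z=\{u\geq\varepsilon_0\}$ contains the origin. Let $Z_*$ be a
maximal $1$-separated subset of $Z$.

\smallskip\noindent\emph{Step 1}: There is $c_0>0$ such that for every compactly supported
continuous $\chi$ with values in $[0,1]$,
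\begin{equation}\label{count}
\cQ(\chi f)\geq c_0\,\#\big\{z\in Z_*:\ \chi\geq4^{-dp'}\text{ on }B_1(z)\big\}.
\end{equation}
Indeed, for such $z$ the uniform continuity of $u$ gives $G(\chi f)\geq c$ on $B_1(z)$. On the other
hand, $G(\chi f)\leq u$, so by \eqref{mass} its average over $B_L(z)$ is at most $c/2$ for a large
fixed $L$. Thus $B_1(z)\times B_L(z)$ contributes at least a fixed positive amount to the integral in
\eqref{coer}, taken with $L+1$. These sets have bounded overlap.

\smallskip\noindent\emph{Step 2}: For every $n$ there are $z_n\in Z$ and $\rho_n\geq1$ such that
\begin{equation}\label{gap}
Z\cap\{\rho_n\leq|x-z_n|\leq n\rho_n\}=\emptyset .
\end{equation}
Suppose that this fails for some $n$. Let $N_*(\rho)=\inf_{z\in Z}\#(Z_*\cap B_\rho(z))$, so that
$N_*(1)\geq1$. For $z\in Z$ and $\rho\geq1$ there is $z'\in Z$ with $2\rho\leq|z-z'|\leq2n\rho$.
Hence $N_*((2n+1)\rho)\geq2N_*(\rho)$, and $N_*(\rho)\geq c\rho^\beta$ for $\rho\geq1$, with some
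$\beta>0$.

Put $N(R)=\#(Z_*\cap B_R)$ and let $R\geq4$. Since $u$ is bounded, the integral of $u^{p+1}$ over
$\{x\in B_R:\dist(x,Z)<4\}$ is at most $CN(5R)$. For $4\leq2^j\leq R$ take a maximal
$2^{j-1}$-separated subset $\{x_i\}$ of $\{x\in B_R:2^j\leq\dist(x,Z)<2^{j+1}\}$. The balls
$B_{2^{j-1}}(x_i)$ cover this set, and Lemma \ref{Lhar} applies to each of them. The balls
$B_{2^{j+2}}(x_i)$ lie in $B_{5R}$, have bounded overlap, and each contains at least $c2^{j\beta}$
points of $Z_*$. So there are at most $C2^{-j\beta}N(5R)$ points $x_i$. Summing over $j$, we get
$$
\int_{B_R}u^{p+1}\leq CN(5R).
$$
Now \eqref{count} and Proposition \ref{Ploc}, in which $a\fm\leq C$, give
$c_0N(R/2)\leq C\varepsilon N(5R)+C_\varepsilon$. With a suitable $\varepsilon$ this reads
$N(R)\leq10^{-d-1}N(10R)+C$ for $R\geq2$. Since $N(R)\leq CR^d$, iteration shows that $N$ is bounded.
This contradicts $N(R)\geq N_*(R)\geq cR^\beta$.

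\smallskip\noindent\emph{Step 3}: We show that, with $C$ independent of $n$,
\begin{equation}\label{decay}
u(x)\leq C|x-z_n|^{-\tau}\quad\text{for }4\rho_n\leq|x-z_n|\leq n\rho_n/3 .
\end{equation}
Translate $z_n$ to the origin. Let $4\rho_n\leq R\leq n\rho_n/3$, $\cA=\{R\leq|x|\leq2R\}$ and
$\mu=\inf_{B_{3R}}u$. By \eqref{gap}, Lemma \ref{Lhar} applies to the balls of radius $R/4$ centred
in $\cA$. Together with \eqref{mass} it gives
\begin{equation}\label{supinf}
\mu\sup_\cA u\leq CR^{-2\tau},\qquad\int_{B_{3R}}f\leq CR^{2\tau}\mu .
\end{equation}
Thus $\sup_\cA u\int_\cA f\leq C$. Divide $\cA$ into $n_0$ shells of equal width, where
$n_0\geq C/\eta$ is fixed. On one of them $\sup u\int f\leq\eta$; let $\Sigma$ be its middle third.
By Lemma \ref{Lreg} and \eqref{mass},
$$
u(x)\leq C\Theta\big(x,R/(3n_0)\big)\leq C\Theta(0,3R)\leq C\mu,\qquad x\in\Sigma .
$$
Use \eqref{shell} for this $\Sigma$. The kernel in the double integral is bounded by
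$C(R+|y|)^{-2\tau}$. So both this integral and $\int_\Sigma u^{p+1}$ are bounded by
$C\mu\int_{B_{3R}}f$. Since $\chi=1$ on $B_2$ and $B_1$ meets $Z_*$, we find from \eqref{count} and
\eqref{supinf} that
$$
c_0\leq\cQ(\chi f)\leq CR^{2\tau}\mu^2 .
$$
Hence $\mu\geq cR^{-\tau}$, and the first bound in \eqref{supinf} gives \eqref{decay}.

\smallskip\noindent\emph{Step 4}: Put $r_n=\sqrt n\rho_n$ and $u_n=r_n^\tau u(z_n+r_n\,\cdot)$. By
\eqref{decay} and (C), a subsequence converges in $\Rd\setminus\{0\}$ to a continuous function $w$
with $w=G_\infty w^p$ and $0\leq w\leq C|x|^{-\tau}$. Let $\chi$ be Lipschitz with values in $[0,1]$,
compactly supported, and equal to $1$ near the origin. By \eqref{count} and scale invariance, the
left hand side of \eqref{exact} for $u_n$ is at least $c_0$ for large $n$.

On the right hand side, $|W|\leq C_\chi|x-y|^{-2\tau}$, and $W$ vanishes if both points are near $0$
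or both are near infinity. So \eqref{tails} and dominated convergence allow us to pass to the limit.
The Pohozaev kernel of $G_\infty$ is zero. With $\zeta=\chi^2$ we obtain
$$
c_0\leq-\frac2{p+1}\int w^{p+1}x\cdot\nabla\zeta
-\frac12\iint\big(\zeta(x)-\zeta(y)\big)(x+y)\cdot\nabla G_\infty(x-y)w^p(x)w^p(y).
$$
Write $x=e^t\vartheta$, $y=e^{t'}\vartheta'$ with $\vartheta,\vartheta'\in\Sd$, and
$v(t,\vartheta)=e^{\tau t}w(x)$. Then
$$
G_\infty(x-y)=e^{-\tau(t+t')}k(t-t';\vartheta,\vartheta'),\qquad
k(t;\vartheta,\vartheta')=c_{d,s}(2\cosh t-2\vartheta\cdot\vartheta')^{-\tau},
$$
and $(x+y)\cdot\nabla G_\infty(x-y)=2e^{-\tau(t+t')}\partial_tk$. The function $v$ is bounded and
solves $v=kv^p$ on $\RR\times\Sd$. If $\zeta$ depends only on $t$, the last inequality becomes
\begin{equation}\label{flux}
c_0\leq-\frac2{p+1}\int\zeta'v^{p+1}
-\iint\big(\zeta(t)-\zeta(t')\big)\,\partial_tk\;v^p(t,\vartheta)v^p(t',\vartheta').
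\end{equation}

\smallskip\noindent\emph{Step 5}: We contradict \eqref{flux} by using Lemma \ref{Lint} on the
cylinder. Note that $k$ has an integrable singularity, decays exponentially in $t$, and satisfies
$|t\partial_tk|\leq C(1+|t|)k$. For $T\geq1$ put
$$
\delta(t)=(1-|t|/T)_+,\qquad\phi=\delta^{p'},\qquad g=\phi v^p,\qquad E=\int\phi^2v^{p+1}.
$$
Since $|\phi'|\leq p'/T$, we have $|kg-\phi v|\leq C/T$. As $\int g\leq CT$, it follows that
$\langle g,kg\rangle\geq E-C$. At an end point of a level interval $I=(\alpha,\beta)$ of
$\{g>\ell\}$ we have $\phi v=\ell^{1/p}\delta$. The concavity of $\delta$ on $[-T,T]$ gives
$\frac12|I|(\delta(\alpha)+\delta(\beta))\leq\int_I\delta$. So the right hand side in Lemma
\ref{Lint} is at most $\frac p{p+1}\int\delta g^{1+1/p}+C=\frac p{p+1}E+C$. Therefore
\begin{equation}\label{cyl}
\frac2{p+1}E+\big\langle g,(t\partial_tk)g\big\rangle\leq C,
\end{equation}
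with $C$ independent of $T$.

Now let $\Lambda=\int_\RR\phi^2=cT$ and $\zeta(t)=\Lambda^{-1}\int_t^\infty\phi^2$. The function
$\sqrt\zeta$ is Lipschitz, so $\zeta$ is admissible in \eqref{flux}. We have
$$
\big|\Lambda(\zeta(t)-\zeta(t'))+(t-t')\phi(t)\phi(t')\big|\leq C|t-t'|^2/T .
$$
For a fixed value of $t-t'$, the left hand side vanishes for all $t$ outside a set of measure
$2T+|t-t'|$. Hence $\Lambda$ times the right hand side of \eqref{flux} differs from the left hand
side of \eqref{cyl} by a quantity bounded independently of $T$. We arrive at $c_0\leq C/T$ for all
$T\geq1$, which is the desired contradiction.
\end{proof}

\subsection{Existence in the supercritical range}

The construction below replaces the shooting method for radial ordinary differential equations by a
fixed point argument.

\begin{theorem}[\textbf{Existence of entire solutions}]\label{Tex}
If $s_p>\sigma_0$, then for every sufficiently small $\alpha>0$ equation \eqref{LE} has a smooth,
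positive, radially non-increasing solution with $u(0)=\alpha$.
\end{theorem}

\begin{proof}
Choose $\varepsilon,\lambda_0>0$ with $\sigma\leq s_p-\varepsilon$ on $(0,\lambda_0]$. Then
$\Psi(\lambda)\geq c\lambda^{s_p}$ on this interval. Since $2s_p<d$, the process is transient. By
\eqref{Four},
\begin{equation}\label{neg}
\cQ(g)\leq-2\varepsilon\langle g,Gg\rangle+C_1\|g\|_2^2,\qquad C_1=2(1+\varepsilon)/\Psi(\lambda_0).
\end{equation}
Fix $\alpha>0$ with $C_1\alpha^{p-1}\leq\varepsilon$. Consider the convex set of continuous, radially
non-increasing functions $u:\bar B_R\to[0,\alpha]$, and the map
$$
u\longmapsto\big(Gf-Gf(0)+\alpha\big)_+,\qquad f=u^p\mathbf 1_{B_R}.
$$
A convolution of radially non-increasing functions is radially non-increasing, and
$G\in L^1_{\rm loc}$. So this is a continuous compact map of the set into itself. Schauder's theorem
gives a fixed point $u_R=(Gf_R-\beta_R)_+$, where $\beta_R\in\RR$ and $u_R(0)=\alpha$.

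We claim that $\beta_R<0$. Suppose that $\beta_R\geq0$. On the boundary of the ball $\{f_R>\ell\}$,
where $0<\ell<\alpha^p$, we have $Gf_R=u_R+\beta_R\geq\ell^{1/p}+\beta_R$. The case of equality in
\eqref{Stein} gives
$$
\frac p{p+1}\langle f_R,Gf_R\rangle+\frac1{2d}\cQ(f_R)\geq\frac p{p+1}\int u_Rf_R+\beta_R\int f_R
\geq\frac p{p+1}\langle f_R,Gf_R\rangle .
$$
Thus $\cQ(f_R)\geq0$. However,
$\|f_R\|_2^2\leq\alpha^{p-1}\int u_Rf_R\leq\alpha^{p-1}\langle f_R,Gf_R\rangle$, so $\cQ(f_R)<0$ by
\eqref{neg}. This proves the claim.

Hence $u_R=Gf_R+|\beta_R|$ in $B_R$, and Lemma \ref{Lmass} applies on $B_M$ for every $M\leq R$. With
\eqref{Gdoub} it gives, for $|x|\leq M/2$,
$$
|\beta_R|+\int_{|y|>M}G(x-y)f_R(y)\,\D y\leq C\,\Psi(M^{-2})^{1/(p-1)} .
$$
By Helly's theorem, $u_R\to u$ pointwise along a sequence $R\to\infty$. The last bound and dominated
convergence yield $u=Gu^p$. Since $u(0)=\alpha$, the function $u$ is positive, and Lemma \ref{Lrep}
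completes the proof.
\end{proof}

\begin{corollary}\label{Cor}
Let Assumption \ref{A2} hold, $d\geq1$ and $p>1$. Then \eqref{LE} has a positive solution if and only
if
$$
d>2s\qquad\text{and}\qquad p>\frac{d+2s}{d-2s}.
$$
This applies to \eqref{mixed}, and to Example \textup{\ref{Ex}(i)} with $n\geq2$ and $s=s_1$.
\end{corollary}

\begin{proof}
The stated condition means $s_p>s$, and $\us=\sigma_0=s$. The cases $s_p<s$, $s_p=s$ and $s_p>s$ are
covered by Theorems \ref{Tsub}, \ref{Tcrit} and \ref{Tex}, respectively. In Example \ref{Ex}(i) we
reduce to $a_1=1$ by multiplying $u$ by a constant.
\end{proof}

\begin{remark}
Theorems \ref{Tsub} and \ref{Tex} locate the critical exponent whenever $\us=\sigma_0$, for instance
in Example \ref{Ex}(ii). Outside Assumption \ref{A2} they do not decide the exponents with
$\us\leq s_p\leq\sigma_0$. For the relativistic operator in dimension $d\geq3$ this is the range
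$\frac{d+2s}{d-2s}\leq p\leq\frac{d+2}{d-2}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BDQ} B. Barrios, L. Del Pezzo and A. Quaas, \emph{Mixed local and nonlocal Laplacian without
standard critical exponent for Lane--Emden equation}, preprint, 2025.

\bibitem{Be} J. Bertoin, \emph{L\'evy Processes}, Cambridge University Press, 1996.

\bibitem{BDVV} S. Biagi, S. Dipierro, E. Valdinoci and E. Vecchi, \emph{Mixed local and nonlocal
elliptic operators: regularity and maximum principles}, Comm. Partial Differential Equations
\textbf{47} (2022), 585--629.

\bibitem{Br} F. Brock, \emph{Continuous Steiner-symmetrization}, Math. Nachr. \textbf{172} (1995),
25--48.

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of
semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. \textbf{42}
(1989), 271--297.

\bibitem{CHVY} J.A. Carrillo, S. Hittmeir, B. Volzone and Y. Yao, \emph{Nonlinear
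aggregation-diffusion equations: radial symmetry and long time asymptotics}, Invent. Math.
\textbf{218} (2019), 889--977.

\bibitem{CLL} W. Chen, C. Li and Y. Li, \emph{A direct method of moving planes for the fractional
Laplacian}, Adv. Math. \textbf{308} (2017), 404--437.

\bibitem{CLO} W. Chen, C. Li and B. Ou, \emph{Classification of solutions for an integral equation},
Comm. Pure Appl. Math. \textbf{59} (2006), 330--343.

\bibitem{FQ} P. Felmer and A. Quaas, \emph{Fundamental solutions and Liouville type theorems for
nonlinear integral operators}, Adv. Math. \textbf{226} (2011), 2712--2738.

\bibitem{GS} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of
nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{34} (1981), 525--598.

\bibitem{JLX} T. Jin, Y.Y. Li and J. Xiong, \emph{The Nirenberg problem and its generalizations: a
unified approach}, Math. Ann. \textbf{369} (2017), 109--151.

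\bibitem{Li} Y.Y. Li, \emph{Remark on some conformally invariant integral equations: the method of
moving spheres}, J. Eur. Math. Soc. \textbf{6} (2004), 153--180.

\bibitem{LZ} Y.Y. Li and L. Zhang, \emph{Liouville-type theorems and Harnack-type inequalities for
semilinear elliptic equations}, J. Anal. Math. \textbf{90} (2003), 27--87.

\bibitem{OAI} OpenAI, preprint on the subcritical H\'enon--Lane--Emden conjecture, 2026.

\bibitem{PQS} P. Pol\'a\v{c}ik, P. Quittner and Ph. Souplet, \emph{Singularity and decay estimates in
superlinear problems via Liouville-type theorems, I}, Duke Math. J. \textbf{139} (2007), 555--579.

\bibitem{SSV} R.L. Schilling, R. Song and Z. Vondra\v{c}ek, \emph{Bernstein Functions: Theory and
Applications}, 2nd ed., de Gruyter, 2012.

\end{thebibliography}

\end{document}
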